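\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}\newcommand{\J}{\mathcal J}
\newcommand{\id}{\mathrm{id}}\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dz}[1]{\|#1\|_{\Z}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\title{Liouville foliations in lattice Aubry-Mather theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A minimal foliation of the harmonic chain survives all smooth small perturbations exactly when its rotation number is Diophantine. This is the content of classical theorems of Moser and Mather. We show that the corresponding statement is false on the lattice $\Z^d$ for every $d\geq2$.

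We give an arithmetic condition on the directions in which a rotation vector deviates from its good rational approximants. Under this condition, the Aubry-Mather set stays connected for all $C^r$-small monotone perturbations of the harmonic lattice. The condition admits rationally independent vectors that are approximated by rational vectors at any prescribed speed.

For $d=2$ the condition is also necessary. This determines the rotation vectors at which an arbitrarily weak smooth substrate can pin the two-dimensional Frenkel-Kontorova lattice.
\end{abstract}

\section{Introduction and outline}
The guiding example of this paper is the Frenkel-Kontorova lattice. Given a $1$-periodic potential $V$, it asks for configurations $x:\Z^d\to\R$ with
\begin{equation}\label{FK}
V'(x_i)-(\Delta x)_i=0,\qquad (\Delta x)_i:=\frac1{2d}\sum_{|j-i|_1=1}(x_j-x_i).
\end{equation}
For every rotation vector $\omega\in\R^d\setminus\Q^d$ there is an Aubry-Mather set of action minimizers. It is either connected or a Cantor set. A connected one is called a \emph{minimal foliation}, and it describes ground states that can slide. A Cantor set describes pinned ground states. Mramor and Rink \cite{MR1} interpolated Aubry-Mather sets by ghost circles and used these to find out what a gap contains. We study the question that comes before this one: when are there gaps?

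There are none if $V=0$. Let us call $\omega$ \emph{stable} if there are $r\in\N$ and $\gamma>0$ such that (\ref{FK}) has a minimal foliation of rotation vector $\omega$ for every smooth $V$ with $\|V\|_{C^r}<\gamma$. We write $|x|$ for the maximum norm and $\dz{x}$ for the distance from $x$ to $\Z^d$. The vector $\omega$ is \emph{Diophantine} if for some $\tau$ one has $\dz{q\omega}\geq(2q)^{-\tau}$ for all $q\in\N$. Otherwise it is \emph{Liouville}.

For $d=1$, Diophantine numbers are stable by Moser's twist theorem \cite{Mos62}, and Liouville numbers are unstable by a theorem of Mather \cite{Mat88}. Mramor and Rink \cite{MR2} extended Mather's theorem to all monotone recurrence relations on $\Z$, and they expected their proof to carry over to lattices. In higher dimensions, Moser's stability theorem for elliptic equations \cite{Mos88} and its recent extension \cite{Ng} assume a Diophantine condition. Gaps have been produced by large perturbations \cite{Ban87}, \cite{MR1}, and by perturbations that are small in a norm of low order \cite{SW}. All this suggests that stable and Diophantine are the same thing. We will see that they are not.

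For $q\in\N$, write $q\omega=p+\eta_q$ with $p\in\Z^d$ and $|\eta_q|=\dz{q\omega}$. The vector $e_q:=\eta_q/|\eta_q|$ is the direction from $p/q$ to $\omega$.

\begin{definition}\label{tame}
A vector $\omega\in\R^d\setminus\Q^d$ is \emph{tame}, with exponent $\tau\geq2$, if for all $q,t\in\N$,
\begin{equation}\label{star}
\dz{q\omega}\log(2t)\leq(2q)^{-\tau}\quad\Longrightarrow\quad\dz{te_q}\geq(2qt)^{-\tau}.
\end{equation}
\end{definition}
\noindent So $\omega$ may lie as close to $p/q$ as it likes, provided that it deviates from $p/q$ in a direction that is Diophantine up to an exponentially large height. Diophantine vectors are tame. For $d=1$ there are no other tame vectors, because then $e_q=\pm1$.

\begin{theorem}[Persistence]\label{A}
Let $\omega\in\R^d\setminus\Q^d$ be tame with exponent $\tau$. There is an $r$, depending only on $\tau$, such that every monotone perturbation (\ref{S}) of the harmonic lattice, of a given range and sufficiently small in $C^r$, has a minimal foliation of rotation vector $\omega$. In particular, $\omega$ is stable.
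\end{theorem}

\begin{theorem}[Liouville vectors]\label{B}
Let $d\geq2$ and let $\phi:\N\to(0,1)$ be any function. There is a dense set of tame $\omega\in\R^d$ such that $1,\omega_1,\ldots,\omega_d$ are rationally independent and $\dz{q\omega}<\phi(q)$ for infinitely many $q$.
\end{theorem}

\begin{theorem}[Characterization]\label{C}
A vector $\omega\in\R^2\setminus\Q^2$ is stable if and only if it is tame.
\end{theorem}

\noindent By Theorems \ref{A} and \ref{B}, no speed of approximation by rational vectors forces instability when $d\geq2$. The order of the quantifiers matters here: $\omega$ is fixed first, and the foliation then exists for a whole neighborhood of potentials. We do not obtain a characterization for $d\geq3$, and we make no attempt to optimize $r$.

The mechanism is geometric. If $\omega$ is very close to $p/q$, a minimizer consists of wide, almost periodic terraces. They are separated by interfaces with normal vector $e_q$. For $d=1$ an interface is a point defect, and a small bump in $V$ traps it. For $d\geq2$ it is an extended object, and if its normal is Diophantine, it averages out the potential and slides. The exponential in (\ref{star}) reflects the strength of the interaction between neighboring interfaces. Such interfaces go back to Bangert \cite{Ban89}. The role of their direction is familiar from the pinning of lattice fronts \cite{CMV}.

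Theorem \ref{A} is not proved by conjugating to the unperturbed foliation with uniform smooth bounds. At Liouville vectors such bounds fail, see (\ref{mass}). Section \ref{setup} fixes the setting, and Section \ref{arith} contains the arithmetic and the proof of Theorem \ref{B}. In Section \ref{branch} we regularize the problem and follow its solution through a resonance. The main technical result is Theorem \ref{linear} in Section \ref{lin}. It is a multiscale analysis in the tradition of \cite{FS} and \cite{BB}, and it uses the ground state substitution of \cite{Koz} and \cite{Mos88}. Its new feature is that singular frequencies are separated by a positivity argument, which needs no information about the shape or the number of the interfaces. Section \ref{pers} proves Theorem \ref{A}. In Section \ref{gaps} we prove Theorem \ref{C}. There we add successive bumps to the potential, as Mather did, and we measure their effect with Percival's functional \cite{Mat82}, \cite{SL}.

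\section{Problem setup}\label{setup}
We work in the framework of \cite[Section 2]{MR1}. Fix a range $\rho\geq1$ and consider the local potentials
\begin{equation}\label{S}
S_j(x)=\frac1{8d}\sum_{|k-j|_1=1}(x_k-x_j)^2+R\big((x_{j+i})_{|i|_1\leq\rho}\big).
\end{equation}
The perturbation $R$ does not change when $1$ is added to all its arguments. It is always small in $C^r$, and it is \emph{monotone}, which means that $\partial_{i,k}S_j\leq0$ for $i\neq k$. Conditions A-E of \cite{MR1} then hold. The choice $R=V(x_j)$ gives (\ref{FK}).

Put $F:=\sum_j\partial_0S_j$, and let $\J:=\{j\in\Z^d:0<|j|_1\leq2\rho\}$ and $U:=\{j:|j|_1=1\}$. The function $F$ depends only on $x_0$ and on the $x_j$ with $j\in\J$. Fix $\omega\notin\Q^d$ and write $\T=\R/\Z$. For $u:\R\to\R$ with $u-\id$ periodic, set
$$x^\theta_j:=u(\theta+j\cdot\omega),\qquad \E(u)(\theta):=F(x^\theta).$$
A continuous nondecreasing $u$ with $\E(u)=0$ is called a \emph{hull function}. The following is standard.

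\begin{lemma}\label{hull}
Hull functions are strictly increasing. A minimal foliation of rotation vector $\omega$ exists if and only if a hull function does.
\end{lemma}
\begin{proof}
Suppose $u(\theta)=u(\theta')$ with $\theta<\theta'$. The solutions $x^\theta\leq x^{\theta'}$ touch, so they coincide by the elliptic Harnack inequality \cite[Section 4]{MR1}. Then $u$ is constant on each translate of $[\theta,\theta']$ over $\Z^d\cdot\omega+\Z$. This group is dense, so $u$ is constant, which is absurd. Hence the $x^\theta$ form a connected, strictly ordered, shift-invariant family of solutions, in which every orbit of the shifts is dense. Such a family consists of minimizers \cite{Mos89}, \cite[Section 10]{MR1}.

Conversely, if $x$ lies in a connected Aubry-Mather set, then $j\cdot\omega+l\mapsto x_j+l$ is increasing and has dense range. So it extends to a hull function.
\end{proof}

\noindent We write $T_jf:=f(\cdot+j\cdot\omega)$ and $\nabla_jf:=T_jf-f$. For $0\leq\varepsilon\leq1$ we define
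$$\E_\varepsilon(u):=\E(u)+\varepsilon(u-\id).$$
The derivative of $\E_\varepsilon$ at $u$ is the operator
$$H\varphi=b\varphi-\sum_{j\in\J}c_jT_j\varphi,\qquad b(\theta)=\varepsilon+\partial_0F(x^\theta),\quad c_j(\theta)=-\partial_jF(x^\theta).$$
Its coefficients are bounded and satisfy
\begin{equation}\label{coef}
b\geq\tfrac12,\qquad c_j\geq0,\qquad c_j=T_jc_{-j},\qquad c_j\geq\tfrac1{4d}\ \text{ for }j\in U.
\end{equation}
So $H$ is symmetric on $L^2(\T)$. For continuous $z>0$ and complex $w$, summation by parts gives the ground state identity
\begin{equation}\label{GS}
\langle H(zw),zw\rangle=\frac12\sum_{j\in\J}\int c_j\,z\,T_jz\,|\nabla_jw|^2+\int z\,(Hz)\,|w|^2.
\end{equation}
Throughout, $C$ and $c$ denote positive constants that depend only on $d$, $\rho$, $\tau$ and $r$.

\section{Tame rotation vectors}\label{arith}
\begin{proof}[Proof of Theorem \ref{B}]
Fix $e=(1,e_2,\ldots,e_d)$ with $|e|=1$, with rationally independent components, and with $e_2=(\sqrt5-1)/2$. Then $\dz{se}\geq c/s$ for all real $s\geq\frac12$.

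We choose primes $q_1<q_2<\ldots$, vectors $p_i\in\Z^d\setminus q_i\Z^d$ and points $\omega^i=(p_i+a_ie)/q_i$ inductively. We require that $0<4a_i<\min\{\phi(q_i),1/q_i\}$, that $\omega^i$ lies outside the $i$-th rational affine hyperplane, and that $|p_{i+1}/q_{i+1}-\omega^i|\leq1/q_{i+1}$. The point $\omega^1$ can be placed in any open set. If each $q_{i+1}$ is large enough, then the limit $\omega$ lies in the same open set and in no rational hyperplane. Moreover, $|\omega-\omega^i|\leq2/q_{i+1}$ and
$$\tfrac12a_i\leq\dz{q_i\omega}\leq2a_i,\qquad\dz{te_{q_i}}\geq c/t\ \text{ whenever }\log(2t)\leq2/a_i.$$
In particular, (\ref{star}) holds at all $q_i$ when $\tau$ is large.

Now let $q_i\leq q<q_{i+1}$. If $q_i$ divides $q$ and $qa_i<\frac12$, then $\eta_q=(q/q_i)\eta_{q_i}$, and (\ref{star}) at $q$ follows from (\ref{star}) at $q_i$. In the remaining cases $\dz{q\omega^i}\geq cq^{-2}$. Indeed, if $qa_i<\frac12$, then $\dz{q\omega^i}\geq1/2q_i$. If $qa_i\geq\frac12$, then $q_i\dz{q\omega^i}\geq\dz{qa_ie}\geq c/q$. It follows that $\dz{q\omega}\geq cq^{-2}$ for $q\leq q_{i+1}^{1/4}$. For larger $q$ we use $|\omega-p_{i+1}/q_{i+1}|\leq\frac12q_{i+1}^{-2}$, which gives $\dz{q\omega}\geq1/2q_{i+1}\geq\frac12q^{-4}$. So for large $\tau$ the premise of (\ref{star}) fails at these $q$, and also at the finitely many $q<q_1$.
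\end{proof}

\noindent Next we show that the resonances of a tame vector are very sparse. Let $\omega$ be tame with exponent $\tau$ and put $\tau_1:=10^7\tau$. Suppose that $\dz{t\omega}<t^{-\tau_1}$ for infinitely many $t\in\N$. Fix a large $Q$, let $\alpha_0:=\min_{t\leq Q}\dz{t\omega}$, and define
\begin{equation}\label{qi}
q_{i+1}:=\min\big\{t\in\N:\dz{t\omega}<\min\{\alpha_i,t^{-\tau_1}\}\big\},\qquad\alpha_{i+1}:=\dz{q_{i+1}\omega}.
\end{equation}
Then $\dz{t\omega}>\alpha_i$ for $t<q_i$. Hence $Q<q_1<q_2<\ldots$, and $q_i$ and the integer vector nearest to $q_i\omega$ have no common divisor.

\begin{lemma}\label{sparse}
For $i\geq1$ one has $\alpha_i\log(2q_{i+1})>(2q_i)^{-\tau}$.
\end{lemma}
\begin{proof}
Write $q,\alpha,e$ for $q_i,\alpha_i,e_{q_i}$, and $q',\alpha'$ for $q_{i+1},\alpha_{i+1}$. With $s:=q'\alpha$ we have $\dz{se}=\dz{qq'\omega}\leq q\alpha'<s$. So $s\geq\frac12$. One component of $e$ is $\pm1$, and therefore $s$ is within $q\alpha'$ of an integer $1\leq t\leq q'$. Then $\dz{te}\leq2q\alpha'<(2qt)^{-\tau}$, so the premise of (\ref{star}) must fail for $q$ and $t$.
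\end{proof}

\begin{lemma}\label{dense}
Let $\beta\in\R^d$, $L\geq2$ and $\sigma\geq250$. If $\dz{t\beta}\geq L^{-\sigma}$ for all integers $1\leq t\leq L^{200}$, then the points $j\cdot\beta$ with $|j|\leq L^{3\sigma}$ meet every arc of $\T$ of length $CL^{-200}$.
\end{lemma}
\begin{proof}
The uniform measure on these points has $t$-th Fourier coefficient at most $CL^{-2\sigma}$ for $1\leq t\leq L^{200}$. Apply the Erd\H os-Tur\'an inequality \cite[Chapter 2]{KN}.
\end{proof}

\section{A regularized problem}\label{branch}
We will obtain the hull function as a limit of solutions of $\E_\varepsilon(u)=0$. From now on,
\begin{equation}\label{exps}
\tau_1=10^7\tau,\qquad\bar\sigma:=250\lceil\tau_1\rceil,\qquad m:=2000\bar\sigma,\qquad r:=2m^2+2.
\end{equation}

\begin{lemma}\label{br}
Let $0<\varepsilon_0\leq1$. If $\|R\|_{C^r}$ is small, then there is a branch of solutions $u_\varepsilon$ of $\E_\varepsilon(u)=0$, defined for $\varepsilon\in(\varepsilon_*,1]$ with $\varepsilon_*<\varepsilon_0$. It is continuous in $C^{m+1}$ and satisfies
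\begin{equation}\label{land}
u_\varepsilon'>0,\qquad|u_\varepsilon-\id|\leq1,\qquad Hu_\varepsilon'=\varepsilon,\qquad H\geq\varepsilon/\sup u_\varepsilon'.
\end{equation}
Either $\varepsilon_*=0$, or $\sup u'_\varepsilon$ is unbounded as $\varepsilon\downarrow\varepsilon_*$. Finally, $u_{\varepsilon_0}-\id\to0$ in $C^{m+1}$ as $\|R\|_{C^r}\to0$.
\end{lemma}
\begin{proof}
For $R=0$ and $u=\id$, the operator $H$ has an inverse of norm at most $1/\varepsilon$ on $C^{m+1}(\T)$. The implicit function theorem gives the branch on $[\varepsilon_0,1]$, and also the last claim.

Differentiating the equation in $\theta$ gives $Hu'=\varepsilon$. So $u'\geq0$ implies $u'\geq c\varepsilon$, and (\ref{GS}) with $z=u'$ gives the lower bound for $H$. The integral $\int_\T S_0(x^{\theta+t})\,d\theta$ does not depend on $t$, whence $\int\E(u)u'=0$. Therefore $\int(u-\id)=\int(u-\id)u'=0$, and $|u-\id|\leq1$.

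The positive operator $b^{-1}\sum c_jT_j$ maps $u'$ to $u'-\varepsilon/b$. By a Neumann series, $H$ is thus invertible on $C^0(\T)$, and $\|H^{-1}\|\leq\varepsilon^{-1}\sup u'$. Differentiating repeatedly, we bound $u-\id$ in $C^{m+1}$, and $H^{-1}$ on $C^{m+1}$, in terms of $\varepsilon^{-1}$ and $\sup u'$. Since $\partial_\varepsilon u=-H^{-1}(u-\id)$, the branch continues as long as these two numbers stay bounded.
\end{proof}

\noindent As $\varepsilon$ decreases past a resonance, interfaces form and $u_\varepsilon$ becomes steep. The next lemma says that it stays flat on the scale $\dz{q\omega}$.

\begin{lemma}[Passing a resonance]\label{pass}
Let $q$ be large and $q\omega=p+\eta_q$, where $p$ and $q$ have no common divisor. Assume $\alpha:=|\eta_q|\leq\varepsilon_0\leq q^{-20}$, and put $\Omega:=q^{1/100}$. Suppose that $\varepsilon_0>\varepsilon_*$ and that $v:=u_{\varepsilon_0}$ satisfies
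\begin{equation}\label{Om}
\Omega^{-1}\leq v'\leq\Omega,\qquad|v''|\leq\Omega.
\end{equation}
For $\varepsilon_*<\varepsilon\leq\varepsilon_0$ write $u_\varepsilon=v\circ K$. Then $\osc(K-\id)\leq2/q$. The function $z:=\Omega\,v'\circ K$ satisfies $1\leq z\leq q$ and $|Hz|\leq q^3\varepsilon_0^{1/4}$. Each of $u_\varepsilon-\id$, $z$, $b$, $c_j$ oscillates by at most $q^3\varepsilon_0^{1/4}$ on intervals of length $\alpha$.
\end{lemma}
\begin{proof}
Put $y:=K-\id$. It vanishes for $\varepsilon=\varepsilon_0$. By continuity in $\varepsilon$, we may assume $\osc y\leq3/q$ while we prove $\osc y\leq2/q$.

Let $z_0:=v'\circ K$, $a_j:=c_jz_0T_jz_0$ and $\Gamma:=\sum_{j\in\J}|\nabla_jy|^2$. Both $\E(u_\varepsilon)$ and $\E(v)\circ K$ are at most $\varepsilon_0$ in absolute value. The arguments of $F$ in these two expressions are $v(T_jK)$ and $v(T_jK-\nabla_jy)$. So Taylor's formula gives
$$\Big|\sum_{j\in\J}a_j\nabla_jy\Big|\leq C\Omega^3(\varepsilon_0+\Gamma).$$
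Fix $\theta_0$ and let $\chi(\theta):=\exp(-\sqrt{\varepsilon_0}\,\dz{q(\theta-\theta_0)}/\alpha)$. Then $|\nabla_j\chi|\leq C\sqrt{\varepsilon_0}\,\chi$ for $j\in\J$, and $\int_\T\chi\,d\theta\leq2\alpha/\sqrt{\varepsilon_0}$. Multiply $\sum a_j\nabla_jy$ by $\chi\cdot(y-y(\theta_0))$ and sum by parts. Every $\nabla_jy$ with $j\in\J$ is a sum of at most $2\rho$ translates of differences in directions from $U$. Hence
$$c\,\Omega^{-2}\int\chi\Gamma\leq C\Omega^2\sqrt{\varepsilon_0}\int\chi\Gamma^{1/2}+C\Omega^3q^{-1}\int\chi(\varepsilon_0+\Gamma).$$
Since $\Omega^5$ is much smaller than $q$, we conclude that $\int\chi\Gamma\leq C\Omega^8\varepsilon_0\int\chi\leq q\alpha\sqrt{\varepsilon_0}$.

We have $\chi(\theta+j\cdot\omega)\geq\frac12$ when $|\theta-\theta_0|\leq\alpha$ and $|j|_1\leq dq$. Telescoping along a lattice path, we get for such $j$ that
\begin{equation}\label{avg}
\frac1\alpha\int_{\theta_0-\alpha}^{\theta_0+\alpha}|\nabla_jy|\,d\theta\leq\gamma:=q^2\varepsilon_0^{1/4}.
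\end{equation}
Some $j\in qU$ has $j\cdot\omega\equiv\alpha$ modulo $1$. Because $K$ is increasing, (\ref{avg}) gives
$$K(\theta_0+\alpha)-K(\theta_0)\leq\frac1\alpha\int_{\theta_0-\alpha}^{\theta_0+\alpha}\big(K(\theta+\alpha)-K(\theta)\big)d\theta\leq\gamma+2\alpha.$$
As $\theta_0$ is arbitrary, $K$ and $y$ oscillate by at most $C\gamma$ on intervals of length $\alpha$. So (\ref{avg}) improves to $|\nabla_jy|\leq C\gamma$ pointwise.

Now choose $j\in[0,q)^d$ with $j\cdot p\equiv1$ modulo $q$. Then $j\cdot\omega$ is within $d\alpha$ of $1/q$ modulo $1$, so $|y(\theta+1/q)-y(\theta)|\leq C\gamma$. Together with the monotonicity of $K$, this yields $\osc y\leq1/q+Cq\gamma\leq2/q$.

The oscillation bounds now follow from (\ref{Om}). Finally, compare $Hz_0(\theta)$ with the third identity of (\ref{land}) for $v$, evaluated at $K(\theta)$. Corresponding coefficients and values differ by at most $C\Omega\gamma$. So $|Hz|\leq C\Omega^3\gamma$.
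\end{proof}

\section{The linearized operator}\label{lin}
\subsection{Scales and hypotheses}
Let $L_0$ be large, depending on $d$, $\rho$ and $\tau$. Given exponents $250\leq\sigma_0=\sigma_1=\sigma_2\leq\sigma_3\leq\ldots\leq\bar\sigma$, we put
$$L_n:=L_0^{8^n},\qquad\kappa_n:=L_n^{-20\sigma_n},\qquad\delta:=\kappa_2^5.$$
Note that $\kappa_{n+1}\leq\kappa_n^8$. We treat two cases at once.
\begin{itemize}
\item In the \emph{resonant case} we are given $q\leq L_0$ with $\alpha:=\dz{q\omega}\leq\delta$. We write $\eta=\eta_q$ and $e=e_q$.
\item In the \emph{nonresonant case} we put $q=\alpha=1$ and $\eta=\eta_1$.
\end{itemize}
In this section and the next, $\alpha$ is the unit of length. Integrals and the $L^2$ norm $\|\cdot\|$ refer to the measure $d\theta/\alpha$, and $D:=\alpha\,d/d\theta$. The \emph{frequency} of $e^{2\pi i\nu\theta}$ is $\xi=\alpha\nu$. For $X\subset\R$, we denote by $P_X$ the projection onto the frequencies in $X$, and by $X[t]$ the closed $t$-neighborhood of $X$. Let $I(\theta):=[\theta-2\alpha,\theta+2\alpha]$, and let $\osc f(\theta)$ be the oscillation of $f$ on $I(\theta)$. For any such interval $I$,
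\begin{equation}\label{sob}
\sup_I|f|^2\leq C\|f\|_{L^2(I)}\big(\|f\|_{L^2(I)}+\|Df\|_{L^2(I)}\big).
\end{equation}
Consequently $\|\osc f\|^2\leq C\|f\|(\|f\|+\|Df\|)$. Also $\|\osc f\|\leq C\|Df\|$.

We consider an operator $H\geq0$ with continuous coefficients as in (\ref{coef}), under the following hypotheses.
\begin{itemize}
\item[{\bf H1.}] There is a continuous $z$ with $1\leq z\leq L_0$ and $|Hz|\leq\delta$. The functions $z$, $b$, $c_j$ oscillate by at most $\delta$ on intervals of length $\alpha$.
\item[{\bf H2.}] For $n\geq1$, the coefficients of $H$ are uniformly within $\kappa_n^4$ of trigonometric polynomials with frequencies in $[-L_n^{1/2},L_n^{1/2}]$. We call the resulting operator $H_n$.
\item[{\bf H3.}] For each $n\geq0$, one of the following holds, where $t$ runs through the integers in $[1,L_n^{200}]$.
\begin{itemize}
\item[(a)] We are in the resonant case and $\dz{te}\geq L_n^{-\sigma_n}$.
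\item[(b)] $\dz{t\omega}\geq L_n^{-\sigma_n}$, and in the resonant case also $L_n\geq\alpha^{-1}\exp(\delta^{1/4}/\alpha)$.
\item[(c)] $H\geq2\kappa_n$.
\end{itemize}
For $n=0$ we require (a) in the resonant case and (b) in the nonresonant case.
\end{itemize}

\begin{definition}
A number $\xi\in\R$ is \emph{$n$-singular} if there is a $\varphi\neq0$ with frequencies in $[\xi-L_n,\xi+L_n]$ and $\langle H\varphi,\varphi\rangle\leq\kappa_n\|\varphi\|^2$.
\end{definition}

\begin{theorem}\label{linear}
Under H1-H3, the following hold for all $n\geq0$.
\begin{itemize}
\item[$(S_n)$] If $\xi$ is $n$-singular and $\xi'$ is $n$-singular or zero, then $|\xi-\xi'|\leq L_n^7$ or $|\xi-\xi'|\geq L_n^{150}$.
\item[$(D_n)$] If $X\subset\R$ contains no $n$-singular number, then for all $\varphi\in L^2(\T)$,
$$\|P_X\varphi\|\leq\kappa_n^{-2}\|P_{X[2L_n]}H\varphi\|+\kappa_n\|\varphi\|.$$
\end{itemize}
\end{theorem}
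\noindent The theorem follows by induction from Lemmas \ref{sep} and \ref{dec} below.

\subsection{Positivity}
The first lemma bounds the decay of a positive supersolution across a terrace.

\begin{lemma}[Harnack inequality]\label{harn}
In the resonant case, let $f>0$ be continuous with $(H+2\delta)f\geq0$. Then for every $\theta_0$,
$$\min_\T f\geq L_0^{-1}\exp(-\delta^{1/4}/\alpha)\min_{I(\theta_0)}f.$$
\end{lemma}
\begin{proof}
Let $g(\theta):=\min_{|h|\leq\alpha}f(\theta+h)$. If $h$ realizes this minimum, then
$$(b(\theta+h)+2\delta)\,g(\theta)\geq\sum_jc_j(\theta+h)\,T_jg(\theta).$$
This shows that $T_jg\leq Cg$ for $j\in U$, and hence for $j\in\J$. By H1 it then shows that $Hg\geq-C\delta g$. We apply (\ref{GS}) with $g$ in the place of $z$ and with $w=z/g$. Since
$$g\,T_jg\,|\nabla_jw|^2=z\,T_jz\,\frac{|\nabla_jw|^2}{w\,T_jw}\geq|\nabla_j\log w|^2,$$
we obtain $\int_\T|\nabla_j\log w|^2d\theta\leq C\delta L_0^2$ for $j\in U$. For a suitable $j\in U$, taking $q$ steps translates by $\alpha$. Thus
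$$\int_\T|\log w(\theta+\alpha)-\log w(\theta)|\,d\theta\leq CL_0^2\sqrt\delta.$$
So the means of $\log w$ over the intervals $I_i=\theta_0+[i\alpha,(i+1)\alpha]$, $0\leq i\leq1/\alpha$, differ by at most $\delta^{1/4}/\alpha$. On $I_0$ we have $w\leq L_0/\min_{I(\theta_0)}f$. Hence each $I_i$ contains a point where $g\geq1/w$ obeys the asserted lower bound. On all of $I_i$, the function $f$ is at least this value of $g$.
\end{proof}

\begin{lemma}\label{flat}
Assume $(S_i)$ and $(D_i)$ for all $i<n$. Let $\psi$ be real, with $\|\psi\|=1$, $\|D\psi\|\leq2\pi L_n$ and $\langle H\psi,\psi\rangle\leq\kappa_n$. Put $w=\psi/z$. Then
$$\|\osc\psi\|\leq L_0^{-4},\qquad\|\nabla_{ij}w\|\leq Cq\kappa_0^{1/2}\quad\text{for }j\in U,\ 0\leq i\leq q.$$
\end{lemma}
\begin{proof}
By (\ref{GS}) and H1, $\|\nabla_jw\|^2\leq C(\kappa_n+\delta)\leq C\kappa_0$ for $j\in U$. This gives the second claim. For the first, we split $\psi$ according to the size of the frequency $\xi$.

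The part with $|\xi|\leq L_0^{-5}$ contributes at most $CL_0^{-5}$ to $\|\osc\psi\|$.

Next consider $L_0^{-5}<|\xi|\leq L_0^{16}$, and write $\xi=\alpha\nu$. Here $\dz{\nu\eta}\geq L_0^{-2\sigma_0}$. In the nonresonant case this is H3(b). In the resonant case $\nu\eta=\xi e$. If the bound failed, $\xi$ would be within $L_0^{-2\sigma_0}$ of an integer $t\neq0$, and then $\dz{te}\leq2L_0^{-2\sigma_0}$, against H3(a). Now the second claim with $i=q$, together with H1, gives
$$\|\psi(\cdot+\eta_k)-\psi\|\leq CL_0^2\kappa_0^{1/2}$$
for each component $\eta_k$ of $\eta$. So this part has norm at most $CL_0^{2-8\sigma_0}$, and it contributes at most $CL_0^{18-8\sigma_0}$.

For $i<n$, the range $L_i^{16}<|\xi|\leq L_{i+1}^{16}=L_i^{128}$ contains no $i$-singular number, by $(S_i)$. Since $0\leq H\leq C$, we have $\|H\psi\|\leq C\kappa_n^{1/2}\leq C\kappa_i^4$. By $(D_i)$, this part has norm at most $2\kappa_i$, and it contributes at most $CL_i^{128}\kappa_i$.

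Finally, the part with $|\xi|>L_n^{16}$ has norm at most $L_n^{-15}$, and its derivative has norm at most $2\pi L_n$. It contributes at most $CL_n^{-7}$.
\end{proof}

\subsection{Separation of singular frequencies}
The modulus of an approximate zero mode of $H$ is again an approximate zero mode. By Lemma \ref{flat} it is almost constant on a typical interval. Its phase must then be almost invariant under lattice steps, and this is an arithmetic restriction on its frequency.

\begin{lemma}\label{sep}
If $(S_i)$ and $(D_i)$ hold for all $i<n$, then $(S_n)$ holds.
\end{lemma}
\begin{proof}
In case H3(c) there are no $n$-singular numbers. Otherwise, write $L,\sigma,\kappa$ for $L_n,\sigma_n,\kappa_n$. Let $\xi$ be $n$-singular, with a corresponding $\varphi$ of norm $1$. Put
$$\psi=|\varphi|,\qquad s=\varphi/\psi,\qquad\tilde\varphi=e^{-2\pi i\xi\theta/\alpha}\varphi,\qquad\tilde s=\tilde\varphi/\psi.$$
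Then $\|D\psi\|\leq\|D\tilde\varphi\|\leq2\pi L$ and
\begin{equation}\label{dia}
\kappa\geq\langle H\varphi,\varphi\rangle=\langle H\psi,\psi\rangle+\frac12\sum_{j\in\J}\int c_j\,\psi\,T_j\psi\,|\nabla_js|^2.
\end{equation}
Both terms on the right are nonnegative. In particular, Lemma \ref{flat} applies to $\psi$.

\emph{Step 1: choice of a base point.} If five nonnegative functions have integral at most $1$, then at some point $\theta_0$ their sum is at most $5\psi(\theta_0)^2$. Write $M=\psi(\theta_0)$, $\theta_{ij}=\theta_0+ij\cdot\omega$ and $I_{ij}=I(\theta_{ij})$, for $j\in U$ and $0\leq i\leq q$. Summing the bounds above over $i$ and $j$ and normalizing, we thus find a $\theta_0$ with
$$M^2\geq\alpha/5,\qquad|w(\theta_{ij})-w(\theta_0)|\leq Cq^2\kappa_0^{1/2}M,\qquad\osc\psi(\theta_{ij})\leq CqL_0^{-4}M,$$
$$\int_{I_{ij}}|D\tilde\varphi|^2\leq CqL^2M^2,\qquad\int_{I_{ij}}\psi\,T_j\psi\,|\nabla_js|^2\leq Cq\kappa M^2.$$
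The second and third inequalities give $\psi\geq M/2$ on $I(\theta_0)$, and $\psi\geq M/4L_0$ on every $I_{ij}$. Since $|D\tilde s|\leq|D\tilde\varphi|/\psi$, it follows that
\begin{equation}\label{env}
\|D\tilde s\|_{L^2(I_{ij})}\leq L^3.
\end{equation}

\emph{Step 2: invariance of the phase.} We construct a set $\mathcal T\subset[0,1]$, independent of $\xi$, that meets every subinterval of length $L^{-190}$, and such that
\begin{equation}\label{ph}
|s(\theta_0+\alpha h)-s(\theta_0)|\leq\tfrac14\quad\text{for }h\in\mathcal T.
\end{equation}
We will use that $|\nabla_js|=|\lambda T_j\tilde s-\tilde s|$ for a constant $\lambda$ of modulus $1$. So the derivative of $|\nabla_js|$ is at most $|D\tilde s|+|T_jD\tilde s|$.

Suppose that H3(a) holds. For $i<q$, Step 1 gives $\int_{I_{ij}}|\nabla_js|^2\leq CL^3\kappa$. Using (\ref{sob}) and (\ref{env}) and summing over $i$, we find
$$|s(\theta+j\cdot\eta)-s(\theta)|\leq L^4\kappa^{1/4}\quad\text{for }\theta\in I(\theta_0),\ j\in U.$$
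Let $\mathcal T$ consist of the numbers $h=l\cdot e\in[0,1]$ with $l\in\Z^d$ and $|l|_1\leq L^{4\sigma}$. It is dense enough by Lemma \ref{dense}, since a component of $e$ equals $\pm1$. The number $\alpha h=l\cdot\eta$ is a sum of $|l|_1$ steps $j\cdot\eta$ with $j\in U$. Order them by always stepping towards $\alpha h$. Then all partial sums lie in $[-\alpha,2\alpha]$, and the left side of (\ref{ph}) is at most $L^{4\sigma+4}\kappa^{1/4}=L^{4-\sigma}$.

Suppose that H3(b) holds. We claim that $\psi\geq L^{-3}$ on all of $\T$. In the nonresonant case, $I(\theta_0)$ covers $\T$ and this follows from Step 1. In the resonant case $n\geq1$, and $\|H_n\psi\|\leq C\kappa^{1/2}$ and $\|DH_n\psi\|\leq CL$. By (\ref{sob}), applied to $H_n\psi$ and to $\psi$, we get $\sup|H\psi|\leq L\kappa^{1/4}$. So $f:=\psi+\delta^{-1}L\kappa^{1/4}z$ satisfies $(H+2\delta)f\geq0$. Since $\delta^{-1}\leq\alpha^{-1}\leq L$, we have $f-\psi\leq L^3\kappa^{1/4}$. Lemma \ref{harn} gives $f\geq L_0^{-1}L^{-1}M/2\geq2L^{-3}$, which proves the claim.

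Now $\|D\tilde s\|\leq CL^4$, and (\ref{dia}) gives $\|\nabla_js\|\leq CL^3\kappa^{1/2}$ for $j\in U$. By (\ref{sob}), $|\nabla_js|\leq L^4\kappa^{1/4}$ on all of $\T$. Let $\mathcal T$ consist of the $h\in[0,1]$ with $\alpha h\equiv l\cdot\omega$ modulo $1$ for some $|l|_1\leq L^{4\sigma}$. It is dense enough by Lemma \ref{dense}, and (\ref{ph}) follows by telescoping.

\emph{Step 3: conclusion.} For $0\leq h\leq L^{-13/2}$, estimate (\ref{env}) gives $|\tilde s(\theta_0+\alpha h)-\tilde s(\theta_0)|\leq L^{-1/4}$. Comparing with (\ref{ph}), we find
$$|e^{2\pi i\xi h}-1|\leq\tfrac12\quad\text{for }h\in\mathcal T\cap[0,L^{-13/2}].$$
The same holds for $\xi'$, so $|e^{2\pi i(\xi-\xi')h}-1|\leq1$ for these $h$. If $L^7<|\xi-\xi'|<L^{150}$, then one of these $h$ is within $L^{-190}$ of $1/(2|\xi-\xi'|)$. This is a contradiction.
\end{proof}

\subsection{Localization in frequency}
\begin{lemma}\label{dec}
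Statement $(D_0)$ holds, and $(S_{n-1})$ and $(D_{n-1})$ imply $(D_n)$.
\end{lemma}
\begin{proof}
Let $X$ contain no $n$-singular number. Suppose that $H'$ has coefficients with frequencies in $[-B,B]$, where $B\leq L_n/10$, and that $\|H-H'\|\leq\kappa_n/2$. Partition $\R$ into intervals with lengths in $[L_n/2,L_n]$. Let $E$ be the set of endpoints of those intervals $J$ that meet $X$. For each such $J$, the definition of $n$-singular numbers gives
$$\tfrac12\kappa_n\|P_J\varphi\|\leq\|P_JH'P_J\varphi\|\leq\|P_JH'\varphi\|+C\|P_{(\partial J)[B]}\varphi\|.$$
Summing the squares over $J$, we obtain
\begin{equation}\label{cut}
\|P_X\varphi\|\leq C\kappa_n^{-1}\big(\|P_{X[2L_n]}H'\varphi\|+\|P_{E[B]}\varphi\|\big).
\end{equation}

For $n=0$ we take $B=\delta^{1/2}$. By H1, smoothing the coefficients gives an $H'$ with $\|H-H'\|\leq C\delta/B$. We use intervals of length $L_0$. Averaging over their position, we can arrange that $\|P_{E[B]}\varphi\|^2\leq B\|\varphi\|^2$. Since $\delta^{1/4}=\kappa_0^{80}$, (\ref{cut}) implies $(D_0)$.

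For $n\geq1$ we take $H'=H_n$ and $B=L_n^{1/2}=L_{n-1}^4$. By $(S_{n-1})$, the $(n-1)$-singular numbers form clusters of diameter at most $L_{n-1}^7$, at mutual distance at least $L_{n-1}^{150}$. So we can choose the partition with all its endpoints at distance at least $L_n/10$ from these clusters. Put $Z_i:=E[2iB]$. For $1\leq i\leq B/25$, we apply $(D_{n-1})$ to the set $Z_i$ and the function $P_{Z_{i+1}}\varphi$. On the frequencies in $Z_i[2L_{n-1}]$, the functions $H'P_{Z_{i+1}}\varphi$ and $H'\varphi$ agree. Hence
$$\|P_{Z_i}\varphi\|\leq\kappa_{n-1}^{-2}\|P_{X[2L_n]}H'\varphi\|+\tfrac12\|P_{Z_{i+1}}\varphi\|.$$
Iteration gives $\|P_{E[B]}\varphi\|\leq2\kappa_{n-1}^{-2}\|P_{X[2L_n]}H'\varphi\|+2^{-B/30}\|\varphi\|$. We insert this in (\ref{cut}) and replace $H'$ by $H$, at the cost $C\kappa_n^4\|\varphi\|$. Since $\kappa_{n-1}^{-2}\leq\kappa_n^{-1/4}$, this proves $(D_n)$.
\end{proof}

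\section{Persistence of foliations}\label{pers}
\subsection{An a priori estimate}
We keep the notation of Section \ref{lin}. Let $u=u_\varepsilon$ lie on the branch of Lemma \ref{br}, and let $H$ be the linearization at $u$. For $N\geq1$ we define
$$Z(N):=\|P_{\{|\xi|>N\}}(u-\id)\|,\qquad A(N):=\delta^{1/4}(N/L_0^{16})^{-m}.$$
Note that $A(N)\geq N^{-m}$, by (\ref{exps}).

\begin{proposition}\label{apriori}
Assume that H1 holds, that $u-\id$ oscillates by at most $\delta$ on intervals of length $\alpha$, and that $Z\leq A$. Then H2 holds and
\begin{equation}\label{C2}
|D(u-\id)|\leq\tfrac12,\qquad|D^2u|\leq\tfrac12.
\end{equation}
If H3 holds as well, then $Z\leq A/2$.
\end{proposition}
\begin{proof}
Let $\Pi_B$ be convolution with a rescaled even Schwartz kernel, whose multiplier equals $1$ on $[-B,B]$ and vanishes outside $[-2B,2B]$. For $B\geq1$ let $v_B:=\id+\Pi_B(u-\id)$. The oscillation bound and the fact that $Du\geq0$ has integral $1$ give
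\begin{equation}\label{vB}
\sup|D^lv_B|+\|D^lv_B\|_{L^1}\leq CB^l\qquad(1\leq l\leq r).
\end{equation}
The oscillation bound, and Bernstein's inequality on dyadic blocks, give
\begin{equation}\label{supb}
\sup|u-v_B|\leq C\min\{\delta,B^{1/2}A(B)\}.
\end{equation}
In the same way, splitting at the frequency $L_0^{16}$, we find $|D^l(u-\id)|\leq CL_0^{48}\delta^{1/4}$ for $l=1,2$. This proves (\ref{C2}).

For $n\leq2$, H2 follows from H1 by applying $\Pi_1$ to the coefficients. For $n\geq3$, take $B=L_{n-1}$. By (\ref{supb}), replacing $u$ by $v_B$ changes the coefficients by at most $CB^{-m/2}$. By (\ref{vB}), applying $\Pi_{B^4/2}$ to the result changes them by at most $CB^{-3m}$. Since $CB^{-m/2}\leq\kappa_n^4$, H2 holds.

For $0\leq h\leq\alpha$, the function $y=u-\id$ satisfies $|y(\cdot+h)-y|\leq\delta$ and $\|y(\cdot+h)-y\|_{L^1}\leq2$. Averaging $\|y(\cdot+h)-y\|^2$ over $h$ gives $Z(1)\leq C\delta^{1/2}$. This proves $Z(N)\leq A(N)/2$ for $N\leq L_0^{16}$.

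Now let $L_n^{16}\leq N<L_{n+1}^{16}$. Put $B=N^{1-1/m}$ and $\varphi=u-v_B$. Then
$$\|\varphi\|\leq Z(B)\leq A(B)=NA(N),\qquad\sup|\varphi|\leq\kappa_n^3.$$
For the second bound, use the first term in (\ref{supb}) if $n\leq2$, and the second term if $n\geq3$. By Taylor's formula,
$$\|H\varphi+\E_\varepsilon(v_B)\|\leq C\kappa_n^3\|\varphi\|.$$
The chain rule and (\ref{vB}) give $\|D^l\E_\varepsilon(v_B)\|\leq CB^l$ for $l=2m^2$. So the part of $\E_\varepsilon(v_B)$ with frequencies $|\xi|\geq N/2$ has norm at most $C(B/N)^l=CN^{-2m}$.

By $(S_n)$, the set $X=\{N<|\xi|\leq2N\}$ contains no $n$-singular number. Also $P_X(u-\id)=P_X\varphi$. Therefore $(D_n)$ yields
$$\|P_X(u-\id)\|\leq C\kappa_n^{-2}N^{-2m}+C\kappa_nNA(N)\leq\tfrac14A(N).$$
Here we used $\kappa_n^{-2}\leq N^{m/2}$ and $N\leq L_n^{128}$. Hence $Z(N)\leq\frac14A(N)+A(2N)\leq\frac12A(N)$.
\end{proof}

\noindent The number $\sup_NZ(N)/A(N)$ depends continuously on $\varepsilon$, because the branch is continuous in $C^{m+1}$. So if $Z\leq A$ at one value of $\varepsilon$, then this bound persists for smaller $\varepsilon$, as long as the other hypotheses of Proposition \ref{apriori} hold. By (\ref{C2}) it implies $\sup u'\leq2/\alpha$, so the branch cannot end in the meantime.

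\subsection{Proof of Theorem \ref{A}}
We will show that $\varepsilon_*=0$ and that the $u_\varepsilon$ are equicontinuous as $\varepsilon\downarrow0$. A subsequence then converges uniformly to a hull function, and Lemma \ref{hull} finishes the proof.

\medskip\noindent\emph{Finitely many resonances.} Suppose that $\dz{t\omega}<t^{-\tau_1}$ for only finitely many $t$. We use the nonresonant case, with all $\sigma_n=\bar\sigma$. If $L_0$ is large, then H3(b) holds for every $n$. For small $R$ and $\varepsilon\leq\delta/2$, H1 holds with $z=1$.

Moreover, $\osc(u_\varepsilon-\id)\leq\delta$ along the whole branch if $R$ is small. Otherwise, Helly's theorem would give a sequence of counterexamples with $R\to0$ that converges to a monotone solution $u$ of the linear equation $\E_\varepsilon(u)=0$ with $R=0$. By Fourier series, $u-\id$ is constant. Monotone functions that converge to a continuous limit do so uniformly, which is a contradiction.

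At $\varepsilon=\delta/2$ we have $Z\leq A$ for small $R$, by Lemma \ref{br}. Hence $\varepsilon_*=0$, and $u_\varepsilon'\leq2$ for all $\varepsilon\leq\delta/2$.

\medskip\noindent\emph{Infinitely many resonances.} Otherwise, define $q_i$ and $\alpha_i$ by (\ref{qi}), with $Q$ large, and let $\varepsilon_i:=q_i^{-\tau_1}$. At \emph{stage} $i\geq1$ we use the resonant case, with
$$q=L_0=q_i,\qquad\alpha=\alpha_i,\qquad\sigma_0=250\tau.$$
Then $\alpha\leq\varepsilon_i$ and $q^3\varepsilon_i^{1/4}\leq\delta=q^{-6400\sigma_0}$. We prove the following by induction on $i$.
\begin{quote}
The branch reaches $\varepsilon_i$. The function $u_{\varepsilon_i}$ satisfies (\ref{Om}) with $\Omega=q_i^{1/100}$, and it satisfies $Z\leq A$ in the units of stage $i$.
\end{quote}
For $i=1$ this holds when $R$ is small, by Lemma \ref{br}. Assume it for $i$, and write $q'=q_{i+1}$ and $\alpha'=\alpha_{i+1}$. For $\varepsilon\leq\varepsilon_i$, Lemma \ref{pass} provides H1 and the oscillation bound for $u_\varepsilon-\id$.

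Let us check H3 for $\varepsilon_{i+1}\leq\varepsilon\leq\varepsilon_i$, assuming $Z\leq A$. If $\alpha\log(2L_n^{200})\leq(2q)^{-\tau}$, we put $\sigma_n=250\tau$, and tameness gives (a). This covers $n\leq2$. For all other $n$ we put $\sigma_n=\bar\sigma$. Then
$$\log L_n\geq\frac{(2q)^{-\tau}}{201\alpha}\geq\frac{\delta^{1/4}}\alpha+\log\frac1\alpha.$$
If $L_n^{200}<q'$, then (\ref{qi}) gives $\dz{t\omega}\geq\min\{\alpha,t^{-\tau_1}\}$ for $t\leq L_n^{200}$, so (b) holds. If $L_n^{200}\geq q'$, then (\ref{land}) and (\ref{C2}) give $H\geq\frac12\alpha\varepsilon_{i+1}\geq2\kappa_n$, so (c) holds.

Therefore the branch reaches $\varepsilon_{i+1}$, and $u:=u_{\varepsilon_{i+1}}$ satisfies $Z\leq A$ in the units of stage $i$. By (\ref{C2}), $u'\leq2/\alpha$ and $|u''|\leq\alpha^{-2}$.

It remains to bound $u'$ from below. Lemma \ref{sparse} says that
\begin{equation}\label{huge}
2q'>\exp\big((2q)^{-\tau}/\alpha\big).
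\end{equation}
Let $n$ be the first index with $L_n\geq1/\alpha$. Then $\kappa_n\geq\alpha^{160\bar\sigma}\geq\varepsilon_{i+1}$, by (\ref{huge}). We have $\|u'\|^2\geq1/\alpha$, $\|Du'\|\leq\alpha^{-3/2}$ and $\langle Hu',u'\rangle=\varepsilon_{i+1}/\alpha$. So Lemma \ref{flat} applies to $\psi=u'/\|u'\|$. By averaging, there is a $\theta_0$ with
$$\alpha+L_0^8\,(\osc\psi(\theta_0))^2\leq2\psi(\theta_0)^2.$$
Thus $u'\geq\frac12$ on $I(\theta_0)$, and Lemma \ref{harn} gives $u'\geq(2q)^{-1}\exp(-\delta^{1/4}/\alpha)$ everywhere. In view of (\ref{huge}), these bounds imply (\ref{Om}) with $\Omega=(q')^{1/100}$.

Finally we change units. The frequency $N$ of stage $i+1$ is the frequency $N\alpha/\alpha'$ of stage $i$. So in the new units,
$$Z(N)\leq(\alpha')^{-1/2}\Big(\frac{N\alpha}{\alpha'q^{16}}\Big)^{-m}\leq(\alpha')^{-1/2}(\alpha'q')^mN^{-m}\leq N^{-m}\leq A(N).$$
This completes the induction, and it shows that $\varepsilon_*=0$.

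By Lemma \ref{pass}, for every $i$ and all $\varepsilon\leq\varepsilon_i$,
$$|u_\varepsilon(\theta)-u_\varepsilon(\theta')|\leq q_i^{1/100}\big(|\theta-\theta'|+2/q_i\big).$$
This is the required equicontinuity. \qed

\section{Opening a gap}\label{gaps}
In this section $d=2$ and $R=V(x_j)$. The exponent $r\geq2$ is now arbitrary, and integrals refer to $d\theta$ again. For measurable $v$ with $v-\id$ bounded and periodic, Percival's functional is
$$W_V(v):=\int_0^1\Big(\frac18\sum_{k=1}^2\big(v(\theta+\omega_k)-v(\theta)\big)^2+V(v(\theta))\Big)d\theta.$$

\begin{lemma}\label{calib}
A hull function $u$ minimizes $W_V$, and it is unique up to translation of $\theta$.
\end{lemma}
\begin{proof}
Let $g_k(x):=u(u^{-1}(x)+\omega_k)$, so that $\sum_k(g_k+g_k^{-1}-2\,\id)=4V'$. The function
$$E_k(x,x'):=\int_{g_k(x)}^{x'}\big(g_k^{-1}(s)-x\big)\,ds$$
is nonnegative, and it vanishes only for $x'=g_k(x)$. It equals $\frac12(x'-x)^2+A_k(x)+B_k(x')$, where $A_k'=g_k-\id$ and $B_k'=g_k^{-1}-\id$. As $B_k'$ is periodic, the integral $\int_0^1\big(B_k(v(\theta+\omega_k))-B_k(v(\theta))\big)d\theta$ does not depend on $v$. Hence
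$$4\big(W_V(v)-W_V(u)\big)=\sum_k\int_0^1E_k\big(v(\theta),v(\theta+\omega_k)\big)d\theta\geq0.$$
If $v$ is another hull function, then equality holds. So $u^{-1}\circ v-\id$ is invariant under both $\omega_k$, and it is constant.
\end{proof}

\begin{proposition}\label{destroy}
Let $\lambda=10(r+1)^2$ and let $a>0$ be small, depending on $r$. Suppose that $\omega=\alpha e\notin\Q^2$ with $\alpha>0$ and $|e|=1$, and that for some $t\in\N$,
$$\alpha\log(2t)\leq a^\lambda,\qquad\beta:=\dz{te}\leq(a/t)^\lambda.$$
Then there is a smooth $V$ with $\|V\|_{C^r}\leq Ca$ that has no hull function of rotation vector $\omega$.
\end{proposition}
\begin{proof}
Put $s=t/a$. Call $V$ \emph{admissible} if $V=a(1-\cos2\pi x)+\psi$, where $\psi\geq0$ is smooth and periodic, vanishes outside $(\frac14,\frac34)+\Z$, and has $\|\psi\|_{C^r}\leq a$. Suppose that every admissible $V$ has a hull function $u$. For an open interval $J\subset(\frac14,\frac34)$, let $\mu_V(J)>0$ be the length of $u^{-1}(J)$. We will construct $V$ and $J$ with $\mu_V(J)=0$.

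\emph{Step 1: terraces.} The step function $\lfloor\theta\rfloor$ has $W_V\leq\alpha/4$. Also $V\geq a/4$ at distance at least $\frac18$ from $\Z$. So by Lemma \ref{calib},
\begin{equation}\label{mass}
\big|\{\theta\in[0,1]:\dz{u(\theta)}\geq\tfrac18\}\big|\leq\alpha/a.
\end{equation}
After a translation we may assume that $|u|\leq\frac18$ on $[-\frac14,\frac14]$. There $V'(u)$ equals $u$ times a function that is at least $2a$. With $\Lambda=\sqrt a/\alpha$, the function $f=\cosh(\Lambda\theta)$ satisfies
$$\tfrac14\sum_k\big(f(\theta+\omega_k)-2f(\theta)+f(\theta-\omega_k)\big)\leq af(\theta).$$
The maximum principle on $[-\frac15,\frac15]$ gives $|u|\leq f/\cosh(\Lambda/5)$. Since $\Lambda\geq a^{1/2-\lambda}\log(2t)$, it follows that
\begin{equation}\label{well}
|u|\leq s^{-\lambda}\quad\text{on }[-\tfrac18,\tfrac18].
\end{equation}

\emph{Step 2: rounding.} For real $n\geq1/\alpha$, put $\mathrm{cost}(n):=\dz{n\omega}$ if $n\in\N$, and $\mathrm{cost}(n):=\dz{n\omega}+s^{-\lambda}$ otherwise. Let $V$ be admissible with $\mu_V(J)\leq1/2n$. Let $\psi\geq0$ vanish outside $J+\Z$, with $\psi\geq h>0$ on an interval $J'\subset J$ and with $V+\psi$ admissible. We claim that
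\begin{equation}\label{round}
\mu_{V+\psi}(J')\leq\frac{C_1\,\mathrm{cost}(n)}{hn},
\end{equation}
where $C_1$ is an absolute constant.

Choose $\zeta\in[0,1/n)$ uniformly at random, and let $K(\theta)$ be the largest point of $\zeta+\Z/n$ in $(-\infty,\theta]$. Define $v=u\circ K$ on $[0,1)$, and extend $v-\id$ periodically.

We first evaluate the integral that defines $W_V$ on the function $u\circ K$ itself. If $\theta$ is uniform in $[0,1)$, then $K(\theta)$ is uniform modulo $1$ and independent of $\theta-K(\theta)$. We can write $K(\theta+\omega_k)=K(\theta)+\omega_k+Y_k$. Here $Y_k$ depends only on $\theta-K(\theta)$, and the mean of $|Y_k|$ is at most $2\dz{n\omega}/n$. The function $y\mapsto\int_0^1(u(x+y)-u(x))^2dx$ has Lipschitz constant $2$ on $[-1,1]$. So the mean of the integral is at most $W_V(u)+C\dz{n\omega}/n$.

If $n\in\N$, then $v=u\circ K$. Otherwise, passing from $u\circ K$ to $v$ only affects values at points $\theta'$ within $\alpha$ of $\Z$. Both values lie between $u(\theta'-1/n)$ and $u(\theta')$. By (\ref{well}), the integral changes by at most $Cs^{-\lambda}/n$.

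Thus the nonnegative quantity $W_V(v)-W_V(u)$ has mean at most $C\,\mathrm{cost}(n)/n$. With probability at least $\frac12$, the grid misses $u^{-1}(J)$, and then $v$ omits $J+\Z$. So there is a $v$ with
$$W_{V+\psi}(v)=W_V(v)\leq W_V(u)+C_1\mathrm{cost}(n)/n.$$
On the other hand, Lemma \ref{calib} gives $\min W_{V+\psi}\geq W_V(u)+h\,\mu_{V+\psi}(J')$. This proves (\ref{round}).

\emph{Step 3: iteration.} Let $N_i:=3^i\lceil t/\alpha\rceil$, and let $\gamma_i>0$ be the infimum of the cost on $[N_i,3N_i]$. Given $0<x<1$, let $\mathcal P(N)\leq x^{-2}$ be the largest number of points $n\omega\in\T^2$, $0\leq n\leq N$, with mutual distances greater than $x$. If $\gamma_i>x$, then such a set for $N=N_i$ can be joined with its translate over $2N_i\omega$. Hence $\mathcal P(N_{i+1})\geq2\mathcal P(N_i)$. So at most $2\log_2(1/x)$ of the $\gamma_i$ exceed $x$. In other words, if $l_i\geq1$ is the rank of $\gamma_i$ in decreasing order, then $\gamma_i\leq2^{-l_i/2}$.

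Suppose that $J$ has length $\ell$, that $\mu_V(J)\leq1/6N_{i_0}$, and that $\gamma_i\leq\Gamma$ for $i_0\leq i<i_1$. We allow $i_1=\infty$. Put $J_{i_0}=J$, and obtain $J_{i+1}$ from $J_i$ by removing a piece of length $\ell/8l_i^2$ at both ends. All $J_i$ contain the middle half $J^*$ of $J$. Let $\psi_i\geq0$ be a standard periodic bump that vanishes outside $J_i+\Z$ and equals $18C_1\gamma_i$ on $J_{i+1}$. Then $\|\psi_i\|_{C^k}\leq C_k\gamma_i(l_i^2/\ell)^k$ for every $k$. So $\psi=\sum_{i_0\leq i<i_1}\psi_i$ is smooth, and
\begin{equation}\label{norm}
\sum_i\|\psi_i\|_{C^r}\leq C\,\Gamma^{1/2}\ell^{-r}.
\end{equation}
Assume that this is small enough to keep all partial sums, added to $V$, admissible. By (\ref{round}) and induction, the potential $V+\psi_{i_0}+\ldots+\psi_{i-1}$ gives $J_i$ a mass of at most $1/6N_i$. Applying (\ref{round}) to this potential and to the sum of all remaining bumps, we find $\mu_{V+\psi}(J_{i+1})\leq1/6N_{i+1}$ for every $i_0\leq i<i_1$. Therefore
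\begin{equation}\label{out}
\mu_{V+\psi}(J^*)\leq1/6N_{i_1},
\end{equation}
where the right side is zero if $i_1=\infty$.

\emph{Step 4: the two rounds.} Put $x_i=N_i\alpha/t\geq1$ and consider the values $n=lt/\alpha$ with $l\in\N$. Their cost is at most $\dz{lte}+s^{-\lambda}$. One component of $te$ is an integer, and the other is at distance $\beta$ from an integer. Choosing $l\in[x_i,3x_i]$ suitably, we get
$$\gamma_i\leq2x_i\beta+s^{-\lambda}\ \text{ for all }i,\qquad\gamma_i\leq2s^{-\lambda}\ \text{ if }x_i\beta\geq1.$$

We start from $V=a(1-\cos2\pi x)$ and divide $(\frac14,\frac34)$ into $\lceil12s\rceil$ equal intervals. By (\ref{mass}), one of them has mass at most $1/6N_0$. Let $i_1$ be the first index with $2x_{i_1}\beta>s^{-2r-4}$. We apply Step 3 to this interval, with $i_0=0$ and $\Gamma=2s^{-2r-4}$. The norm (\ref{norm}) is at most $Cs^{-2}\leq a/2$. If $\beta=0$, then $i_1=\infty$, and (\ref{out}) is the desired contradiction.

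If $\beta>0$, let $i_2\geq i_1$ be the first index with $x_{i_2}\beta\geq1$. Then $N_{i_2}/N_{i_1}\leq6s^{2r+4}$. We divide $J^*$ into $N_{i_2}/N_{i_1}$ equal intervals. By (\ref{out}), one of them has mass at most $1/6N_{i_2}$, and its length is at least $cs^{-2r-5}$. We apply Step 3 to it, for all $i\geq i_2$ and with $\Gamma=2s^{-\lambda}$. The norm (\ref{norm}) is at most $Cs^{r(2r+5)-\lambda/2}\leq a/2$. So the resulting potential is admissible, and it gives mass zero to an open interval. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Tame vectors are stable by Theorem \ref{A}. Suppose that $\omega$ is not tame, and fix $r$. For every large $\tau$ there are $q$ and $t$ that violate (\ref{star}). Then $\eta_q$ satisfies the hypotheses of Proposition \ref{destroy}, with $a=(2q)^{-\tau/\lambda}$. Let $\tilde V$ be the resulting potential and put $V(x)=q^{-2}\tilde V(qx)$. Its norm $\|V\|_{C^r}\leq Cq^ra$ is arbitrarily small for large $\tau$.

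Suppose that $V$ has a hull function $u$ of rotation vector $\omega$. Then $u+1/q$ is one too. By Lemma \ref{calib}, $u+1/q=u(\cdot+h)$ for some $h$, and iterating $q$ times shows that $h=1/q$. So $\theta\mapsto q\,u(\theta/q)$ is a hull function for $\tilde V$ of rotation vector $q\omega$, and hence also of rotation vector $\eta_q$. This is impossible. By Lemma \ref{hull}, $V$ has no minimal foliation of rotation vector $\omega$, so $\omega$ is not stable.
\end{proof}

\end{document}
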